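\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{notation}[thm]{Notation}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\pd}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\ome}{\omega}
\newcommand{\La}{\Lambda}
\newcommand{\ul}{\mathrm{ul}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cB}{\mathcal{B}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{\bf Movement of invasion fronts for the damped wave equation in Euclidean space}
\author{Claude}
\date{Autonomous unpublished manuscript}
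\maketitle

\begin{abstract}
We study the damped wave equation with a Fisher--KPP nonlinearity in any space dimension $n$
and for any strength of the reaction. For all compactly supported data of finite energy and every
direction $\ome$, we prove convergence at the distance $ct-\frac{n+2}{2\lambda}\log t$ from the origin,
with an algebraic rate. The limit is a translate of the critical front, the negative of such a
translate, or zero, according to the sign of a continuous amplitude $A(\ome)$. We show that $A>0$ for
small positive perturbations of the unstable state. This establishes the logarithmic delay predicted
by Ebert and van Saarloos for this equation.

No comparison principle is needed for these results. We split the solution operator into its heat
part and its wave part in a Lorentz frame attached to the front.\\

\noindent{\it Keywords and phrases}. Damped wave equation, Fisher--KPP equation, pulled front,
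logarithmic delay, diffusion phenomenon.\\
\noindent 2020 {\it Mathematics Subject Classification}: 35L71, 35B40, 35C07, 35K57.
\end{abstract}

\section{Introduction}

Let $u_0\in H^1(\R^n)$ and $u_1\in L^2(\R^n)$ be real-valued and compactly supported.
Our subject is the {\it hyperbolic Fisher--KPP equation}
\begin{equation}\label{DW}
\begin{cases}
(\pd_t^2-\Delta+\pd_t)u=f(u), & x\in\R^n,\ t>0,\\
(u,\pd_tu)(x,0)=(u_0,u_1)(x), & x\in\R^n,
\end{cases}
\end{equation}
under the following standing assumption:
\begin{enumerate}
\item[$(f)$] The function $f\in C^1(\R)$ is odd and is concave on $[0,\infty)$. It satisfies $f(1)=0$,
$a:=f'(0)>0$ and $f(u)=au+O(u^2)$ near $0$. Moreover $|f'(u)|\le C(1+|u|^{p-1})$ for some
$p>1$ with $(n-2)p\le n$.
\end{enumerate}
Examples are $a(u-u^3)$ for $n\le3$, $au(1-|u|)$ for $n\le4$, and $au(1-|u|)/(1+|u|)$ for every $n$.
The growth condition makes \eqref{DW} globally well posed in $H^1\times L^2$ (see [Str]).

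Equations of this kind arise for nonlinear transmission lines and for populations that move with finite
speed ([DO, H, GR2]). If a relaxation time $\tau>0$ is inserted in the classical Fisher--KPP equation,
\begin{equation}\label{tau}
\tau\pd_t^2v+\pd_tv=\Delta v+f_0(v),
\end{equation}
then $u(x,t)=v(\sqrt\tau x,\tau t)$ solves \eqref{DW} with $f=\tau f_0$. Since $a$ is arbitrary,
we allow every relaxation time.

The state $u=0$ is unstable, and a localized perturbation invades it. Put
\begin{equation}\label{const}
\gamma=\sqrt{1+4a},\quad c=\frac{2\sqrt a}{\gamma},\quad \lambda=\gamma\sqrt a,\quad
m(t)=ct-\frac{n+2}{2\lambda}\log t .
\end{equation}
Monotone plane fronts connecting $1$ to $0$ exist for a range of speeds, the smallest of which is $c$.
We write $U(\ome\cdot x-ct)$ for the front of speed $c$, the {\it critical front}, normalized by
$U(\xi)\sim\xi e^{-\lambda\xi}$ as $\xi\to\infty$. The {\it selection problem} asks whether compactly
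supported data produce this front, and where it is located.

For $\tau=0$ and non-negative data the answer is classical:
In [KPP, AW], the speed was determined;
In [B], Bramson found the logarithmic delay and the convergence to a single front for $n=1$;
In [G], G\"artner found the coefficient $(n+2)/(2\lambda)$ for general $n$;
In [HNRR, NRR], the one-dimensional results were derived from a heat equation with a Dirichlet condition;
In [D, RRR], convergence in each direction was proved.
These works rest on the maximum principle or on probability.
Ebert and van Saarloos [ES] predicted by formal asymptotics that the delay $\frac{3}{2\lambda}\log t$ is
universal for one-dimensional pulled fronts, and \eqref{tau} is one of their examples.
Avery and Scheel [AS] and Avery [A] proved this prediction without a comparison principle for parabolic
equations and systems on the line, for open sets of data close to a truncated front.
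We refer to [AHS] for a survey.

Less is known for \eqref{DW}, and the results closest to ours are one-dimensional:
In [DO, H], travelling fronts were constructed, and [BCN] studies the fronts of a related model;
In [GR1], Gallay and Raugel proved that the fronts are stable, allowing large perturbations under
positivity conditions when $\tau$ is small;
In [GR2], they showed for every $\tau$ that small perturbations of the critical front decay like $t^{-3/2}$;
In [GJ], Gallay and Joly proved global convergence for a bistable nonlinearity, where no delay occurs.
The perturbations in [GR1, GR2] decay faster than the front itself, which excludes compactly supported
data. To our knowledge, selection with the logarithmic delay has remained open for \eqref{DW} even when
$n=1$. One obstacle is that the hyperbolic maximum principle needs $n\le3$, $f'\ge-1/4$ and sign conditions
on the data.

For $A\in\R$ put
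\[
U_A(\xi)=\sgn(A)\,U\big(\xi-\lambda^{-1}\log|A|\big)\quad(A\ne0),\qquad U_0=0 .
\]
For every $n\ge1$, $a>0$ and $\eta>0$ we prove the following:
\begin{enumerate}
\item[(1)] To every compactly supported datum, of any sign and size, there corresponds a continuous function
$A:S^{n-1}\to\R$ such that
\[
u(x,t)=U_{A(\ome)}\big(\ome\cdot x-m(t)\big)+O(t^{-1/3+\eta})
\]
in the energy norm on the unit ball centered at $r\ome$. This holds uniformly in $\ome$ and in
$r\ge m(t)-L$, for each fixed $L$ (Theorem \ref{main}).
\item[(2)] If $A(\ome)\neq0$, the outermost level set in the direction $\ome$ lies at
$m(t)+\lambda^{-1}\log|A(\ome)|+\mathrm{const}+O(t^{-1/3+\eta})$. If $A(\ome)=0$, its lag behind $m(t)$ tends
to infinity (Corollary \ref{level}).
\item[(3)] For small data, $A(\ome)$ is asymptotic to an explicit multiple of
$\int(u_1+(1+2a)u_0)e^{\lambda\ome\cdot x}dx$ (Theorem \ref{small}). In particular, small positive
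perturbations of $0$ select the critical front in all directions. So do all data in the range of the
maximum principle (Proposition \ref{large}).
\end{enumerate}
Thus the long time behavior of the invasion front depends on the data only through one function on the
sphere. This function can change sign and can vanish (Example \ref{odd}). We do not describe the
solution far behind the front, and we do not treat the correction of order $t^{-1/2}$ also predicted in [ES].

These results cannot be read off from the parabolic theory, since even $c$ and $\lambda$ differ from their
parabolic values $2\sqrt a$ and $\sqrt a$. The diffusion phenomenon takes place in another frame.
After a Lorentz transformation of speed $c$ and multiplication by $e^{\lambda(\ome\cdot x-ct)}$, the linear
part of \eqref{DW} becomes exactly the linear damped wave operator. Its solution operator has the
{\it Nishihara decomposition}
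\begin{equation}\label{decomp}
S_n(t)=J_n(t)+e^{-t/2}\mathbf{W}_n(t)
\end{equation}
into a heat part and a wave part. This is due to [MN, HO, N] for $n\le3$. Sakata and Wakasugi [SW]
obtained it in all dimensions, together with endpoint $L^p$-$L^q$ estimates, and used it to show that a
first moment of the data locates the hot spots. We use it to show that a first moment locates the front.
The nonlinearity concentrates near a hyperplane, and the endpoint estimates are exactly strong enough to
replace $S_n(t)$ by the heat semigroup. Reflection in that hyperplane then gives the Dirichlet picture
of [HNRR].

In place of the maximum principle we use one weighted energy inequality (Lemma \ref{energy}). Its weights
are supersolutions of the heat equation in dimension $n+2$. Weights built from heat supersolutions were
used for damped waves in [SoW], following [TY]. Our computation also borrows from the relative entropy
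method [MMP] and from the backward heat kernel weight of [St].

The plan is the following. Section 2 introduces the moving frame and the decomposition. Section 3 states
the preliminary estimates, which are proved in Section 6. Section 4 contains the convergence theorem,
and Section 5 deals with the amplitude.\\

\noindent{\bf Notation.}
\begin{itemize}
\item Constants $C$ may differ at each occurrence. Besides \eqref{const}, we put
\[
\nu=\frac c2=\frac{\lambda}{\gamma^2},\qquad \beta=\frac{n+2}2,\qquad q=\min\{2,p\},\qquad h(u)=au-f(u).
\]
By $(f)$, the function $h$ is odd and non-decreasing.
\item $B_r(x)$ is the ball of radius $r$ about $x$. We write $y=(y_1,y')\in\R\times\R^{n-1}$,
$e_1=(1,0)$ and $\xi_+=\max\{\xi,0\}$.
\item $\|v\|_x=\|v\|_{L^2(B_1(x))}$ and $\|v\|_{\ul}=\sup_x\|v\|_x$. The local energy norm is
\[
E[v](x,t)=\big(\|v(\cdot,t)\|_x^2+\|\nabla v(\cdot,t)\|_x^2+\|\pd_tv(\cdot,t)\|_x^2\big)^{1/2}.
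\]
We use the same symbol in the variables $(y,s)$ introduced below.
\item $X_R$ is the space of pairs $(u_0,u_1)\in H^1\times L^2$ supported in $\overline{B_R(0)}$, with norm
$\|u_0\|_{H^1}+\|u_1\|_{L^2}$.
\item $G(y,t)=(4\pi t)^{-n/2}e^{-|y|^2/(4t)}$, and $P_n(t)$ is convolution with $G(\cdot,t)$.
\end{itemize}

\section{Decomposition of the solution in the moving frame}

\subsection{The equation in the moving frame}

Fix $\ome\in S^{n-1}$ and write $x=(\ome\cdot x)\ome+x'$, identifying $\ome^\perp$ with $\R^{n-1}$. Put
\begin{equation}\label{boost}
y_1=\gamma^2(\ome\cdot x-ct),\quad y'=\gamma x',\quad s=\gamma^2(t-c\,\ome\cdot x),\quad
z(y,s)=e^{\nu y_1}u(x,t).
\end{equation}
Since $\gamma^2(1-c^2)=1$, the change of variables is $\gamma$ times a Lorentz transformation.
We have $t=s+cy_1$ and $dy\,ds=\gamma^{n+1}dx\,dt$.

\begin{prop}\label{frame}
For every distribution $u$,
\[
e^{\nu y_1}(\pd_t^2-\Delta_x+\pd_t-a)u=\gamma^2(\pd_s^2-\Delta_y+\pd_s)z .
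\]
Hence the differential equation in \eqref{DW} is equivalent to
\begin{equation}\label{zeq}
(\pd_s^2-\Delta+\pd_s)z+N(y_1,z)=0,\qquad N(y_1,z)=\gamma^{-2}e^{\nu y_1}h(e^{-\nu y_1}z).
\end{equation}
\end{prop}

\begin{proof}
We have $\pd_t^2-\Delta_x=\gamma^2(\pd_s^2-\Delta_y)$, $\pd_t=\gamma^2(\pd_s-2\nu\pd_1)$ and
$a=\gamma^2\nu^2$. It remains to use $e^{\nu y_1}(\pd_1+\nu)^2e^{-\nu y_1}=\pd_1^2$.
\end{proof}

Note that $N(y_1,\cdot)$ is non-decreasing and vanishes at $0$.

\subsection{The critical front}

The profile $U$ solves $\gamma^{-2}U''+cU'+f(U)=0$, which is the classical KPP front equation at its
minimal speed. We recall ([KPP, AW]; see also [GR2]) that $U'<0$, $U(-\infty)=1$, and
\begin{equation}\label{U}
e^{\lambda\xi}U(\xi)=\xi_++O(1),\qquad U(\xi)+|U'(\xi)|\le C\min\{1,e^{-\lambda\xi/2}\}\qquad(\xi\in\R).
\end{equation}
For $\alpha\in\R$, the function
\[
Z_\alpha(y_1)=e^{\nu y_1}U_{\gamma^2\alpha}(y_1/\gamma^2)
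\]
is a stationary solution of \eqref{zeq}. It is convex for $\alpha>0$, and $Z_{-\alpha}=-Z_\alpha$.
Therefore \eqref{U} gives
\begin{equation}\label{Z}
\begin{gathered}
|Z_\alpha(y_1)-\alpha(y_1)_+|\le C|\alpha|\big(1+\big|\log|\alpha|\big|\big),\\
|Z_\alpha'|\le|\alpha|,\qquad |Z_\alpha|\le e^{\nu y_1},\qquad |N(y_1,Z_\alpha)|\le C|Z_\alpha| .
\end{gathered}
\end{equation}

\subsection{Decomposition of the solution operator}

Let $S_n(t)g$ be the solution of $(\pd_t^2-\Delta+\pd_t)v=0$ with data $(0,g)$. Let $W^{(0)}(t)$ be the
corresponding operator for the free wave equation, and put $W^{(j+1)}(t)=\int_0^t\tau W^{(j)}(\tau)\,d\tau$.
We quote the following from [SW, Theorem 2.4, Remark 2.6 and Lemma 5.2]; for $n=1$ see also [MN].

\begin{thm}[{[SW]}]\label{SW}
The decomposition \eqref{decomp} holds with
\[
\mathbf{W}_n(t)=\sum_{0\le j\le(n-2)_+/2}\frac{1}{8^jj!}W^{(j)}(t)
\]
and with $J_n(t)$ the convolution with a bounded function supported in $\overline{B_t(0)}$. For $t>0$,
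\begin{gather*}
\|J_n(t)g\|_{L^\infty}\le C\|g\|_{L^\infty},\qquad
\|(J_n(t)-P_n(t))g\|_{L^\infty}\le Ct^{-1}\|g\|_{L^\infty},\\
\|(J_n(t)-P_n(t))g\|_{L^\infty}\le Ct^{-\beta}\|g\|_{L^1}.
\end{gather*}
\end{thm}

\begin{cor}\label{SP}
For compactly supported $g\in L^2$, we have
\begin{align*}
\|(S_n(t)-P_n(t))g\|_{\ul}&\le C(1+t)^{-1}\|g\|_{\ul} &&(t>0),\\
\|(S_n(t)-P_n(t))g\|_{\ul}&\le Ct^{-\beta}\big(\|g\|_{L^1}+\|g\|_{\ul}\big) &&(t\ge1).
\end{align*}
\end{cor}

\begin{proof}
By Theorem \ref{SW}, the kernel of $J_n(t)-P_n(t)$ has $L^1$ norm at most $C(1+t)^{-1}$ and $L^\infty$ norm
at most $Ct^{-\beta}$. By Minkowski's inequality, the norm of a convolution operator with respect to
$\|\cdot\|_{\ul}$ is at most the $L^1$ norm of its kernel. This treats the heat part.
The operator $W^{(j)}(t)$ has norm at most $t^{2j+1}$ on $L^2$, and its kernel is supported in
$\overline{B_t(0)}$. Hence $\|\mathbf{W}_n(t)g\|_{\ul}\le C(1+t)^{2n}\|g\|_{\ul}$, and the factor
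$e^{-t/2}$ takes care of the wave part.
\end{proof}

\section{Preliminary estimates}

We collect here four lemmas. Their proofs are given in Section 6.
We write $\Box=\pd_t^2-\Delta_x$, and we extend the solution $u$ of \eqref{DW} by zero to $t<0$.

\begin{lem}\label{slice}
There are $R_*,C>0$, depending only on $n$ and $a$, with the following property. Let $\cB$ be the ball of
radius $R_*$ about a point of the $(x,t)$-space, and let $v\in H^1(\cB)$ satisfy $\Box v\in L^2(\cB)$.
Then, in the variables $(x,t)$ as well as in the variables $(y,s)$, the Cauchy data of $v$ near the center
are continuous in time with values in $H^1\times L^2$, and the value of $E[v]$ at the center is at most
$C(\|v\|_{H^1(\cB)}+\|\Box v\|_{L^2(\cB)})$.
\end{lem}

\begin{notation}\label{class}
Given $R$, we fix $s_0\ge1$ so large that, for every $\ome$, no ball $\cB$ centered in $\{s\ge s_0\}$ meets
$\overline{B_R(0)}\times\{t=0\}$. For $\ell,K\ge1$, let $\cZ(\ell,K)$ be the set of solutions
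$z\in C([s_0,\infty);H^1)\cap C^1([s_0,\infty);L^2)$ of \eqref{zeq} such that
\begin{enumerate}
\item[(Z1)] $E[z](y,s)\le Ke^{\nu y_1}$ for all $y\in\R^n$ and $s\ge s_0$;
\item[(Z2)] $\supp z(\cdot,s)\subset B_{s+K}(\ell e_1)$ for all $s\geq s_0$;
\item[(Z3)] $\|z(\cdot,s_0)\|_{H^1}+\|\pd_sz(\cdot,s_0)\|_{L^2}\le K$.
\end{enumerate}
Values $\ell>1$ will be needed only for small data in Section 5.
\end{notation}

\begin{lem}\label{bound}
For every bounded subset of $X_R$ there is $K$ such that, for all data in this subset and all $\ome$,
we have $\sup_{x,t}E[u](x,t)\le K$ and $z\in\cZ(1,K)$. Moreover, the left-hand side of {\rm(Z3)} is at most
$K\|(u_0,u_1)\|_{X_R}$.
\end{lem}

\begin{lem}\label{nonlin}
Let $z\in\cZ(\ell,K)$. With a constant $C$ independent of $\ell$ and $z$,
\[
\|N(\cdot,z(\cdot,s))\|_y\le C\min\big\{e^{\nu y_1},\ E[z](y,s),\ e^{-(q-1)\nu y_1}E[z](y,s)^q\big\}.
\]
\end{lem}

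For the last lemma, let $\cN(y_1,w)$ be continuous, non-decreasing in $w$, and zero for $w=0$.
For a solution $w$ of
\begin{equation}\label{weq}
(\pd_s^2-\Delta+\pd_s)w+\cN(y_1,w)=0,
\end{equation}
we put
\begin{align*}
\rho[w]&=w_s^2+|\nabla w|^2+ww_s+\tfrac12w^2+2\int_0^w\cN(y_1,v)\,dv,\\
D[w]&=w_s^2+|\nabla w|^2+w\,\cN(y_1,w).
\end{align*}
The monotonicity of $\cN$ gives
\begin{equation}\label{equiv}
\tfrac16(w^2+w_s^2+|\nabla w|^2)\le\rho[w]\le2(w^2+D[w]).
\end{equation}
For parameters $\ep,k>0$, for $d\in\{n,n+2\}$ and for $y\in\R^n$, let
\[
\f_d(y,\tau)=\tau^{-d/2+\ep}\Big(1+\frac{|y|^2}{4k\tau}\Big)^{-k}.
\]

\begin{lem}\label{energy}
For $0<\ep<1/4$ there is $k_0\ge n+4$ such that, for each $k\ge k_0$, the following holds with positive
constants $\delta,\tau_0,C$ depending only on $n,\ep,k$. Let $y^0\in\R^n$ and $b=y^0_1$. On a time interval on
which $\tau\ge\tau_0$, let $\Phi$ be one of the weights
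\begin{enumerate}[{\rm(i)}]
\item $\Phi=1/\f_n(y-y^0,\tau)$ with $\tau=s+\mathrm{const}$;
\item $\Phi=1/\f_{n+2}(y-y^0,\tau)$ with $\tau=s+\mathrm{const}$;
\item $\Phi=\f_{n+2}(y-y^0,\tau)$ with $\tau=\mathrm{const}-s$.
\end{enumerate}
Let $w\in C(H^1_{\rm loc})\cap C^1(L^2_{\rm loc})$ solve \eqref{weq}, with
$E[w](y,s)+\|\cN(\cdot,w)\|_y=O(1+|y|)$ on that interval. In the cases {\rm(i)} and {\rm(ii)}, suppose also
that $w$ has bounded support. Then $\Sigma(s)=\int\rho[w]\Phi\,dy$ satisfies
\begin{equation}\label{en1}
\Sigma'(s)+\delta\int D[w]\Phi\,dy\le C\int_{\{y_1<b+1\}}w^2\Phi\,dy .
\end{equation}
In the case {\rm(i)}, the right-hand side can be replaced by $0$.
\end{lem}

By \eqref{equiv}, the inequality \eqref{en1} also implies
\begin{equation}\label{en2}
\Sigma'(s)+\frac\delta2\Sigma(s)\le C\int w^2\Phi\,dy .
\end{equation}

\section{Movement of the fronts}

In this section, constants may depend on $n,f,s_0,K$ and on the auxiliary parameters $\eta,j,B$.
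They never depend on $\ell$, on $z\in\cZ(\ell,K)$, or on the time. The number $\eta>0$ is small but arbitrary.

\subsection{Concentration of the nonlinear term}

We abbreviate $N(y_1,z(y,s))$ to $N$ or $N(s)$.

\begin{prop}\label{decay}
Let $z\in\cZ(\ell,K)$, $T\ge s_0$ and $\La=T+\ell^2$. For all $\eta>0$, $j\in\N$ and $B>0$, we have:
\begin{enumerate}[$(1)$]
\item $E[z](y,T)\le C$ for all $y$.
\item $\int(|z|+|z_s|)(y,T)\,dy\le C\ell\La^{-1/2+\eta}$.
\item $E[z](y,T)\le C\ell\La^{-\beta+\eta}(1+|y'|^2/\La)^{-j}$ whenever $y_1\le B\log\La$.
\item $\|N(T)\|_y\le C\ell\La^{-\beta+\eta}(1+|y_1|)^{-j}(1+|y'|^2/\La)^{-j}$ for all $y$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose $0<\ep<1/4$ with $(n+3)\ep\le\eta$, and then $k\ge\max\{k_0,2j,2\beta/\ep\}$. We apply Lemma
\ref{energy} to $w=z$ and $\cN=N$, and we write $\rho=\rho[z]$.

Take the weight (i) with $y^0=\ell e_1$ and $\tau=s+\tau_0$. By (Z2), (Z3) and Lemma \ref{nonlin}, we have
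$\Sigma(s_0)\le C$. Hence
\begin{equation}\label{free}
\int\rho(y,s)\Big(1+\frac{|y-\ell e_1|^2}{s}\Big)^kdy\le Cs^{-n/2+\ep}\qquad(s\ge s_0).
\end{equation}
This proves (1), and it proves the other assertions when $\La$ is bounded. So let $\La$ be large.
By (Z2), the support of $z$ for $s\le T$ lies in $B_{C\La}(0)$, and we only need to consider $|y|\le C\La$.
We may enlarge $B$ so that $\nu B\ge\beta+j$. Then (3) follows from (Z1) if $y_1<-B\log\La$.
It remains to prove (2), and to prove (3) for $|y_1|\le B\log\La$; we deduce (4) at the end.

{\it Case $T\le\La^{1-\ep}$.} Here $\ell^2\ge\La/2$. By \eqref{free} and the Schwarz inequality, the
integral in (2) is at most $CT^{\ep/2}$, which gives (2). For $\zeta\in B_1(y)$, we have
$|\zeta-\ell e_1|^2\ge C^{-1}(\La+|y'|^2)$. Thus \eqref{free} gives
$E[z](y,T)^2\le C\La^{-\ep k}(1+|y'|^2/\La)^{-k}$, which implies (3).

{\it Case $T>\La^{1-\ep}$.} Put
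\[
b=-B'\log\La,\qquad \sigma=\ell^2+\La^\ep,\qquad s_1=\max\{s_0,\ \ell^2\La^{-\ep}/2\},
\]
where $2\nu B'=n+3\beta+3k$. Then
\[
s_1\le\min\{T/2,\sigma\},\qquad \sigma/s_1\le C\La^\ep,\qquad |\ell-b|^2\le C\sigma .
\]
The two weights used below are at most $C\La^{\beta+2k}$ on the support of $z$. By (Z1), the time integral
of the right-hand side of \eqref{en1} is therefore at most
\begin{equation}\label{bdry}
C\La\cdot\La^{\beta+2k}\cdot\La^{n-1}e^{2\nu b}=C\La^{-2\beta-k}.
\end{equation}

We first use the weight (ii) with $y^0=be_1$ and $\tau=s+\sigma$, on $[s_1,T]$. By \eqref{free},
\[
\Sigma(s_1)\le C\sigma^\beta s_1^{-n/2+\ep}=C\sigma(\sigma/s_1)^{n/2}s_1^\ep\le C\ell^2\La^{(n/2+2)\ep}.
\]
For $T/2\le s\le T$ we have $\La/2\le s+\sigma\le2\La$. Hence \eqref{en1} and \eqref{bdry} yield
\begin{equation}\label{forward}
\int\rho(\zeta,s)\Big(1+\frac{|\zeta-be_1|^2}{\La}\Big)^kd\zeta\le C\ell^2\La^{-\beta+(n/2+3)\ep}
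\qquad(T/2\le s\le T).
\end{equation}
Since $(n/2-\beta)/2=-1/2$, the Schwarz inequality gives (2).

Next we use the weight (iii) with $y^0=(b,y')$ and $\tau=T-s+\La^\ep$, on $[T/2,T]$. At $s=T/2$ we have
$\La^{1-\ep}/2\le\tau\le2\La$. Moreover,
\[
1+\frac{|y'|^2}{\La}\le2\Big(1+\frac{|\zeta-y^0|^2}{\La}\Big)\Big(1+\frac{|\zeta-be_1|^2}{\La}\Big).
\]
It follows that
\[
\Phi(\zeta,T/2)\le C\La^{-\beta+(\beta+1)\ep}\Big(1+\frac{|y'|^2}{\La}\Big)^{-k}
\Big(1+\frac{|\zeta-be_1|^2}{\La}\Big)^k .
\]
At $s=T$ we have $\Phi\ge C^{-1}\La^{-\beta\ep}$ on $B_1(y)$, because $|y-y^0|\le C\log\La$.
Now \eqref{en1}, \eqref{bdry} and \eqref{forward} give
\[
E[z](y,T)^2\le C\ell^2\La^{-2\beta+(2n+6)\ep}\Big(1+\frac{|y'|^2}{\La}\Big)^{-k},
\]
and (3) follows.

To prove (4), put $\kappa=(q-1)\nu\le\nu$. By Lemma \ref{nonlin} and (1), we have
$\|N(T)\|_y\le Ce^{-\kappa|y_1|}$ for all $y$. This gives (4) for $|y_1|\ge B\log\La$, provided that
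$\kappa B\ge2(\beta+j)$. For $|y_1|\le B\log\La$, we use $\|N(T)\|_y\le CE[z](y,T)$ and (3) with $\eta/2$
in place of $\eta$.
\end{proof}

Integrating (4) with $j$ large, we obtain, for $\La=s+\ell^2$,
\begin{equation}\label{Nint}
\int(1+|y_1|)\Big(1+\frac{|y|}{\sqrt\La}\Big)|N(s)|\,dy\le C\ell\La^{-3/2+\eta}.
\end{equation}

\begin{cor}\label{moment}
For $z\in\cZ(\ell,K)$ and $i=0,1$, put $I_i(s)=\int y_1^i(z+z_s)(y,s)\,dy$. Then the limit
$I_\infty=\lim_{s\to\infty}I_1(s)$ exists, and
\[
|I_0(s)|+|I_1(s)-I_\infty|\le C\ell(s+\ell^2)^{-1/2+\eta}.
\]
\end{cor}

\begin{proof}
The bound for $I_0$ follows from Proposition \ref{decay} (2). By \eqref{zeq}, we have $I_1'=-\int y_1N\,dy$,
and \eqref{Nint} applies.
\end{proof}

\subsection{Shape of the leading edge}

We now use the decomposition of Section 2.3. Note that the error below is uniform in $y$.

\begin{prop}\label{edge}
Let $z\in\cZ(1,K)$. For $T\ge s_0$, we have
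\[
\Big\|z(\cdot,T)-I_\infty\frac{(y_1)_+}{T}G(\cdot,T)\Big\|_{\ul}\le CT^{-\beta+\eta}.
\]
\end{prop}

\begin{proof}
We may assume that $T$ is large, and it suffices to prove the estimate with $2\eta$ in place of $\eta$.
On unit balls whose centers satisfy $y_1\le1$, both terms are $O(T^{-\beta+\eta})$, by Proposition
\ref{decay} (3). So we consider only centers with $y_1\ge1$.

Let $\chi(s)$ be smooth, equal to $0$ near $s_0$ and to $1$ for $s\ge s_0+1$. Then
\[
(\pd_s^2-\Delta+\pd_s)(\chi z)=Q:=-\chi N+(\chi''+\chi')z+2\chi'z_s .
\]
The function $Q$ obeys the same bounds as $N$, namely Proposition \ref{decay} (4) and \eqref{Nint} with
$\ell=1$. Duhamel's formula reads $z(\cdot,T)=\int_{s_0}^TS_n(T-s)Q(s)\,ds$. Put
\[
v=\int_{s_0}^TP_n(T-s)Q(s)\,ds .
\]
We apply the second estimate of Corollary \ref{SP} for $s\le T/2$ and the first one for $s\ge T/2$. This gives
\begin{equation}\label{zv}
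\|z(\cdot,T)-v\|_{\ul}\le CT^{-\beta}+CT^{-\beta+\eta}\log T .
\end{equation}

Let $b=-(\beta/\nu)\log T$, and let $\zeta^*=(2b-\zeta_1,\zeta')$ be the reflection of $\zeta$ in the
hyperplane $\{\zeta_1=b\}$. If $y_1\ge0$, then (Z1) gives $\|z(\cdot,T)\|_{y^*}\le KT^{-\beta}$. By \eqref{zv},
we also have $\|v\|_{y^*}\le CT^{-\beta+2\eta}$. We may therefore replace $z(y,T)$ by
\begin{gather*}
v(y)-v(y^*)=\int_{s_0}^T\!\!\int H(y,\zeta,T-s)\,Q(\zeta,s)\,d\zeta\,ds,\\
H(y,\zeta,\tau)=G(y-\zeta,\tau)-G(y-\zeta^*,\tau).
\end{gather*}
With $\zeta^\vartheta=\vartheta\zeta+(1-\vartheta)\zeta^*$, we have
\begin{equation}\label{H}
H(y,\zeta,\tau)=-2(\zeta_1-b)\int_0^1\pd_1G(y-\zeta^\vartheta,\tau)\,d\vartheta .
\end{equation}

The times $T-1\le s\le T$ contribute at most $CT^{-\beta+\eta}$ in $\|\cdot\|_{\ul}$, since $P_n(\tau)$ is a
contraction for this norm. For $T/2\le s\le T-1$ and $\tau=T-s$, the formula \eqref{H} gives
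\[
|H|\le C|\zeta_1-b|\,\tau^{-(n+1)/2}e^{-|y'-\zeta'|^2/(4\tau)} .
\]
By Proposition \ref{decay} (4), we get $\int|HQ|\,d\zeta\le C\tau^{-1}T^{-\beta+\eta}\log T$. These times thus
contribute at most $CT^{-\beta+\eta}(\log T)^2$.

For $s\le T/2$, the mean value theorem gives
\[
|\pd_1G(y-\zeta^\vartheta,T-s)-\pd_1G(y,T)|\le CT^{-\beta}\big(|\zeta|+|b|+\sqrt s\big).
\]
By \eqref{Nint}, replacing $\pd_1G(y-\zeta^\vartheta,T-s)$ by $\pd_1G(y,T)$ in \eqref{H} costs at most
\[
CT^{-\beta}(\log T)^2\int_{s_0}^{T/2}s^{-1+\eta}\,ds\le CT^{-\beta+2\eta}.
\]
What remains is
\[
-2\pd_1G(y,T)\int_{s_0}^{T/2}\!\!\int(\zeta_1-b)Q\,d\zeta\,ds
=\frac{y_1}{T}G(y,T)\big(I_1(T/2)-bI_0(T/2)\big).
\]
By Corollary \ref{moment}, the last factor is $I_\infty+O(T^{-1/2+\eta}\log T)$. Since
$|y_1|T^{-1}G(y,T)\le CT^{-\beta+1/2}$, the assertion follows.
\end{proof}

\subsection{Convergence to the critical front}

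Proposition \ref{edge} says nothing yet at the front, where $z$ is as small as the error. We gain a further
power of $T$ by applying Lemma \ref{energy} to the difference between $z$ and a stationary solution.

\begin{prop}\label{inner}
Let $z\in\cZ(1,K)$ and $B>0$. For large $T_0$, put $\alpha=(4\pi)^{-n/2}I_\infty T_0^{-\beta}$. If
$|T-T_0|\le\sqrt{T_0}$ and $|y|\le B\log T_0$, then
\[
E[z-Z_\alpha](y,T)\le CT_0^{-\beta-1/3+\eta}.
\]
\end{prop}

\begin{proof}
The function $w=z-Z_\alpha$ solves \eqref{weq} with
\[
\cN(y_1,w)=N(y_1,Z_\alpha+w)-N(y_1,Z_\alpha),
\]
which is non-decreasing in $w$. By Proposition \ref{decay} (1), Lemma \ref{nonlin}, (Z1) and \eqref{Z}, we have
\begin{equation}\label{wcrude}
E[w](y,s)+\|\cN(\cdot,w)\|_y\le C(1+|y|),\qquad \|w(\cdot,s)\|_y\le Ce^{\nu y_1}.
\end{equation}
Put $L=T_0^{1/3}$. For $T-2L^2\le s\le T$, we have
\[
\big|s^{-\beta}e^{-|y|^2/(4s)}-T_0^{-\beta}\big|\le CT_0^{-\beta-1}(L^2+|y|^2).
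\]
Since $|I_\infty|\le C$ and $L^3=T_0$, Proposition \ref{edge} and \eqref{Z} give, for these $s$ and all $y$,
\begin{equation}\label{wouter}
\|w(\cdot,s)\|_y\le CT_0^{-\beta+\eta}\Big(1+\frac{|y|}{L}\Big)^3 .
\end{equation}

Fix a small $\ep>0$ and $k=k_0$. We use the weight (iii) with
\[
y^0=be_1,\qquad b=-\nu^{-1}(\beta+1)\log T_0,\qquad \tau=T-s+T_0^\ep .
\]
For $T-2L^2\le s\le T-L^2$ we have $L^2\le\tau\le3L^2$, so \eqref{wouter} yields
\[
\int w^2\Phi\,dy\le CT_0^{-2\beta+2\eta}L^{-2\beta+2\ep+n}=CT_0^{-2\beta+2\eta}L^{-2+2\ep}.
\]
By \eqref{wcrude}, we have $\Sigma(T-2L^2)\le CT_0$. Integrating \eqref{en2} over this interval, we obtain
\[
\Sigma(T-L^2)\le CT_0e^{-\delta L^2/2}+CT_0^{-2\beta+2\eta}L^{-2+2\ep}.
\]
On $[T-L^2,T]$ we use \eqref{en1}. Since $\int\Phi\,dy'\le C$, the second bound in \eqref{wcrude} shows that
its right-hand side is at most $Ce^{2\nu b}=CT_0^{-2\beta-2}$. Hence
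\[
\Sigma(T)\le CT_0^{-2\beta-2/3+2\eta+\ep}.
\]
At $s=T$ we have $\Phi\ge C^{-1}T_0^{-\beta\ep}$ on $B_1(y)$ when $|y|\le B\log T_0$. As $\eta$ and $\ep$ are
arbitrary, the proposition follows from \eqref{equiv}.
\end{proof}

For $i=0,1$, put
\begin{gather*}
\psi_i(x,t)=(\ome\cdot x-ct)^ie^{\lambda(\ome\cdot x-ct)},\\
M_i(\ome)=\int\big((u_0+u_1)\psi_i-u_0\pd_t\psi_i\big)(x,0)\,dx .
\end{gather*}
Since $\lambda c=2a$, we have
\begin{equation}\label{M0}
M_0(\ome)=\int\big(u_1+(1+2a)u_0\big)e^{\lambda\ome\cdot x}dx .
\end{equation}

\begin{lem}\label{ident}
Let $u$ solve \eqref{DW} with data in $X_R$. For $S\ge s_0$ and $i=0,1$, we have
\[
I_i(S)=\gamma^{n-1+2i}\Big(M_i(\ome)-\iint_{\{t>0,\ s<S\}}h(u)\psi_i\,dx\,dt\Big).
\]
\end{lem}

\begin{proof}
The extension of $u$ by zero satisfies
\[
(\pd_t^2-\Delta+\pd_t-a)u=(u_0+u_1)\delta_0(t)+u_0\delta_0'(t)-h(u),
\]
where $\delta_0$ is the Dirac measure. Its support meets $\{s\le S+1\}$ in a compact set.
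We test the identity of Proposition \ref{frame} against $y_1^i\chi(s)$, where $\chi=1$ for $s\le S$ and
$\chi=0$ for $s\ge S+1$. The side containing $z$ gives $-\gamma^2\int\chi'(s)I_i(s)\,ds$. On the other side
we use $y_1^ie^{\nu y_1}=\gamma^{2i}\psi_i$ and $dy\,ds=\gamma^{n+1}dx\,dt$. Finally, we let $\chi$ tend to the
characteristic function of $\{s\le S\}$.
\end{proof}

\begin{thm}\label{main}
Assume $(f)$, and let $u$ be the solution of \eqref{DW} with $(u_0,u_1)\in X_R$.
\begin{enumerate}[$(1)$]
\item The integral in
\begin{equation}\label{A}
A(\ome)=\frac{\gamma^{n+3}}{(4\pi)^{n/2}}\Big(M_1(\ome)-\int_0^\infty\!\!\int h(u)\psi_1\,dx\,dt\Big)
\end{equation}
converges absolutely, and $A$ is a continuous function of $(\ome,u_0,u_1)\in S^{n-1}\times X_R$.
\item For every $\eta>0$ there is $C$, uniform on bounded subsets of $X_R$, such that for all $t\ge2$,
$\ome\in S^{n-1}$ and $r\ge0$,
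\begin{align*}
&\big\|u(x,t)-U_{A(\ome)}(\ome\cdot x-m(t))\big\|_{H^1(B_1(r\ome))}\\
&\quad+\big\|\pd_tu(x,t)+cU'_{A(\ome)}(\ome\cdot x-m(t))\big\|_{L^2(B_1(r\ome))}
\le Ct^{-1/3+\eta}\big(1+e^{-\lambda(r-m(t))}\big).
\end{align*}
\end{enumerate}
\end{thm}

\begin{proof}
By Lemma \ref{bound}, we have $z\in\cZ(1,K)$ with $K$ independent of $\ome$.

(1) The part of the integral over $\{s\le s_0\}$ is taken over a compact set, and the rest converges
absolutely by \eqref{Nint}. Lemma \ref{ident} gives
\begin{equation}\label{AI}
A(\ome)=\gamma^2(4\pi)^{-n/2}I_\infty .
\end{equation}
By the same lemma and the continuous dependence of $u$ on the data, $I_1(S)$ is continuous in
$(\ome,u_0,u_1)$. By Corollary \ref{moment}, it converges to $I_\infty$ uniformly on bounded sets.

(2) The left-hand side is bounded, by Lemma \ref{bound} and \eqref{U}, so we may assume that $t$ is large.
Fix $t$ and $\ome$, and consider the travelling front
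\[
\bar u(x,t')=U_{A(\ome)t^{-\beta}}(\ome\cdot x-ct')
=U_{A(\ome)}\big(\ome\cdot x-ct'+\beta\lambda^{-1}\log t\big).
\]
We have to estimate $E[u-\bar u](r\ome,t)$. By \eqref{AI}, we have $e^{\nu y_1}\bar u=Z_\alpha$, where $\alpha$ is
as in Proposition \ref{inner} with $T_0=t$. The point $(r\ome,t)$ has the coordinates
\[
y_1=\gamma^2(r-ct),\qquad y'=0,\qquad s=t-cy_1 .
\]
Let $\cB$ be the ball of Lemma \ref{slice} about this point, and put $B=(\beta+1)/\lambda$.

Suppose that $|r-ct|\le B\log t$. Proposition \ref{inner}, with a larger constant in place of $B$, applies on
all slices $\{s=T\}$ that meet $\cB$. It gives
\[
\|u-\bar u\|_{H^1(\cB)}\le Ce^{-\lambda(r-ct)}t^{-\beta-1/3+\eta}=Ct^{-1/3+\eta}e^{-\lambda(r-m(t))}.
\]
On these slices, $(f)$, (Z1) and the H\"older and Sobolev inequalities give
$\|f(u)-f(\bar u)\|_y\le C\|u-\bar u\|_{H^1(B_1(y))}$. Therefore
$\Box(u-\bar u)=f(u)-f(\bar u)-\pd_t(u-\bar u)$ obeys the same bound in $L^2(\cB)$, and Lemma \ref{slice} gives
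the estimate.

If $r<ct-B\log t$, the right-hand side of the estimate is at least $C$, and there is nothing to prove.

If $r>ct+B\log t$, then $E[\bar u](r\ome,t)\le Ct^{-1}$ by \eqref{U}. For $r>t+R+1$, the solution $u$ vanishes
on $B_1(r\ome)$. Otherwise $\cB\subset\{s\ge s_0\}$. In that case Proposition \ref{decay} (1) and Lemma
\ref{slice} give, as above, $E[u](r\ome,t)\le Ce^{-\lambda(r-ct)}\le Ct^{-1}$.
\end{proof}

For $n=1$, the $H^1$ norm controls the supremum, so the convergence is pointwise. In higher dimensions a
finite-energy solution need not be continuous, and we define level sets through local averages.
For $0<\theta<1$, let $r_\theta(\ome,t)$ be the supremum of those $r\ge0$ for which the mean of $u(\cdot,t)$ over
$B_1(r\ome)$ has modulus at least $\theta$, with $\sup\emptyset=0$. Let $\xi_\theta$ be the unique number for
which the mean of $U(\xi_\theta+x_1)$ over $B_1(0)$ equals $\theta$.

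\begin{cor}\label{level}
Uniformly on compact subsets of $\{\ome\mid A(\ome)\ne0\}$, we have
\[
r_\theta(\ome,t)=ct-\frac{n+2}{2\lambda}\log t+\frac1\lambda\log|A(\ome)|+\xi_\theta+O(t^{-1/3+\eta}).
\]
If $A(\ome)=0$, then $r_\theta(\ome,t)-m(t)\to-\infty$.
\end{cor}

\begin{proof}
The mean of $U(\xi+x_1)$ over $B_1(0)$ decreases from $1$ to $0$ with a negative derivative.
Apply Theorem \ref{main} (2) for $r\ge m(t)-L$, with $L$ large and fixed.
\end{proof}

\section{Application of the moment formula: sign of the amplitude}

For small data we can compute the amplitude to leading order. The factor $\log(1/\mu)$ below is known for
the parabolic equation on the line ([BBD, MRR]), where a moment identity of the type \eqref{A} also plays a role.

\begin{thm}\label{small}
Assume $(f)$, and let $R,\eta>0$. There is $C$ such that, for all $(u_0,u_1)\in X_R$ with norm
$\mu\in(0,1/e]$ and all $\ome\in S^{n-1}$,
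\[
\Big|A(\ome)-\frac{\gamma^{n+3}}{(4\pi)^{n/2}\lambda}\,M_0(\ome)\log\frac1\mu\Big|
\le C\mu\Big(\log\frac1\mu\Big)^\eta .
\]
\end{thm}

\begin{proof}
Put $\ell=\nu^{-1}\log(1/\mu)\ge1$ and $\tilde z(y,s)=\mu^{-1}z(y-\ell e_1,s)$. Since $\mu^{-1}=e^{\nu\ell}$, the
function $e^{-\nu y_1}\tilde z$ is a translate of $u$. Hence $\tilde z$ solves \eqref{zeq}. By Lemma \ref{bound}, it
belongs to $\cZ(\ell,K)$ with $K$ independent of $\mu$ and $\ome$.

The first moment of $\tilde z$ is $\mu^{-1}(I_1(s)+\ell I_0(s))$, and it tends to $\mu^{-1}I_\infty$ because
$I_0(s)\to0$. Corollary \ref{moment}, applied to $\tilde z$ at $s=s_0$, gives
\[
|I_\infty-I_1(s_0)-\ell I_0(s_0)|\le C\mu\ell^{2\eta}.
\]
By Lemma \ref{bound}, we have $I_1(s_0)=O(\mu)$. On bounded time intervals, $\|u\|_{H^1}\le C\mu$ and
$\|h(u)\|_{L^2}\le C\mu^q$. So Lemma \ref{ident} gives $I_0(s_0)=\gamma^{n-1}M_0(\ome)+O(\mu^q)$.
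We conclude from \eqref{AI}, since $\ell=\gamma^2\lambda^{-1}\log(1/\mu)$, $\ell\mu^{q-1}\le C$, and $\eta$ is
arbitrary.
\end{proof}

\begin{cor}\label{hair}
Let $(\phi_0,\phi_1)\in X_R$ be such that $\phi_1+(1+2a)\phi_0$ is non-negative and not identically zero.
For all sufficiently small $\ep>0$, the data $\ep(\phi_0,\phi_1)$, and all data in a neighborhood of them in $X_R$,
satisfy $A>0$ on $S^{n-1}$. Their solutions converge to the critical front in every direction, with the delay
$\frac{n+2}{2\lambda}\log t$.
\end{cor}

\begin{proof}
By \eqref{M0}, we have $M_0\ge C^{-1}\ep$ on $S^{n-1}$. Apply Theorems \ref{small} and \ref{main}.
\end{proof}

Where the maximum principle is available, smallness can be dropped. The next result covers the logistic
nonlinearity $au(1-u)$ with $a\le1/4$ and, for instance, all non-zero data with $u_0=0$ and $0\le u_1\le1/2$.

\begin{prop}\label{large}
In addition to $(f)$, let $n\le3$ and $f'\ge-1/4$ on $[0,1]$. Let $(u_0,u_1)\in X_R$ be non-zero. Suppose that
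the solution $v^0$ of the free wave equation with data $(u_0,u_1+u_0/2)$ satisfies $0\le v^0\le1+t/2$.
Then $0\le u\le1$, and $A>0$ on $S^{n-1}$.
\end{prop}

\begin{proof}
Put $f_*(u)=f(u)+u/4$. The function $v=e^{t/2}u$ solves
\[
v(t)=v^0(t)+\int_0^tW^{(0)}(t-t')\,e^{t'/2}f_*\big(e^{-t'/2}v(t')\big)\,dt' .
\]
For $n\le3$ the operator $W^{(0)}$ preserves positivity, and $f_*$ is non-decreasing on $[0,1]$. The function
$e^{t/2}$ solves the same equation with $1+t/2$ in place of $v^0$. Hence the Picard iterates starting from $0$
stay between $0$ and $e^{t/2}$, and they are monotone with respect to $v^0$. They converge to $v$, since $f_*$ is
Lipschitz on $[0,1]$.

Thus $0\le u\le1$, and $u$ dominates the solution with data $\ep(u_0,u_1)$ for $0<\ep<1$. Since $U_A(\xi)$ is
strictly increasing in $A$, Theorem \ref{main} shows that the amplitudes are ordered in the same way.
By Theorem \ref{small}, it now suffices to prove $M_0>0$.

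Put $a_0=\int u_0e^{\lambda\ome\cdot x}dx$ and $a_1=\int(u_1+u_0/2)e^{\lambda\ome\cdot x}dx$. The function
\[
\int v^0(x,t)e^{\lambda\ome\cdot x}dx=a_0\cosh\lambda t+\lambda^{-1}a_1\sinh\lambda t
\]
is non-negative and not identically zero. So $a_0$ and $a_1+\lambda a_0$ are non-negative and not both zero.
Since $\lambda<\gamma^2/2$, we get $M_0=(a_1+\lambda a_0)+(\gamma^2/2-\lambda)a_0>0$.
\end{proof}

\begin{ex}\label{odd}
Let $u_0=0$ and $u_1=\ep x_1\phi(x)$, where $\phi\ge0$ is a non-zero radial function in $C_0^\infty(\R^n)$.
Then $M_0(\ome)$ is a positive multiple of $\ep\ome_1$. For small $\ep$, the solution converges to a translate of
$U$ in the directions with $\ome_1\ge1/2$, and to a translate of $-U$ in those with $\ome_1\le-1/2$.
Since $u$ is odd in $x_1$, we have $A(\ome)=0$ when $\ome_1=0$. Thus all three alternatives in
Theorem \ref{main} occur for a single solution when $n\ge2$.
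\end{ex}

\section{Appendices}

\subsection{Proofs of the local estimates}

\begin{proof}[Proof of Lemma \ref{slice}]
Choose $R_*$ so large that the concentric ball of radius $R_*/2$ contains the spatial unit balls about the center
in both coordinate systems. Let $\chi\in C_0^\infty(\cB)$ equal $1$ on that smaller ball. Then $\chi v$ has compact
support, and
\[
\|\Box(\chi v)\|_{L^2}\le C\big(\|v\|_{H^1(\cB)}+\|\Box v\|_{L^2(\cB)}\big).
\]
Since $\Box=\gamma^2(\pd_s^2-\Delta_y)$, in either system $\chi v$ is the solution of an inhomogeneous wave
equation which vanishes in the past. The standard energy estimate gives the assertion.
\end{proof}

\begin{proof}[Proof of Lemma \ref{bound}]
Put $F(u)=\int_{|u|}^1f(v)\,dv$, so that $F\ge0$ and $F'=-f$. By concavity, $f'(1)<0$, and for $|u|\ge1$ we have
\[
F(u)\le-uf(u),\qquad -uf(u)\ge|f'(1)|\,|u|(|u|-1).
\]
Hence $-uf(u)\ge\kappa(u^2+F(u))-C$ on $\R$, for some $\kappa>0$. The density
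$e=u_t^2+|\nabla u|^2+uu_t+u^2/2+2F(u)$ satisfies
\[
\pd_te-\dv\big((2u_t+u)\nabla u\big)+u_t^2+|\nabla u|^2-uf(u)=0 .
\]
We multiply this by $\Phi=\exp(-\kappa'|x-x_0|)$, with $\kappa'>0$ small, and integrate. This gives
\[
\frac{d}{dt}\int e\,\Phi\,dx+\kappa''\int e\,\Phi\,dx\le C
\]
with $\kappa''>0$, uniformly in $x_0$. Therefore $E[u]$ is bounded.

By $(f)$ and the Sobolev inequality, $\|f(u)\|_x\le CE[u]$. The extended function $u$ satisfies
$\Box u=f(u)-u_t$ outside $\overline{B_R(0)}\times\{t=0\}$. So Lemma \ref{slice} gives the regularity of $z$ for
$s\ge s_0$, and it gives (Z1).

The support of $u$ lies in the cone $\{|x|\le t+R\}$, which \eqref{boost} maps onto the cone
$\{|y-\gamma^2cRe_1|\le s+\gamma^2R\}$. This gives (Z2). The slice $s=s_0$ meets the cone in a compact set, and on
bounded time intervals $\|u\|_{H^1}+\|u_t\|_{L^2}\le C\|(u_0,u_1)\|_{X_R}$. Another application of Lemma
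\ref{slice} gives (Z3) and the last assertion.
\end{proof}

\begin{proof}[Proof of Lemma \ref{nonlin}]
Put $v=e^{-\nu y_1}z$. By (Z1), we have
\[
\|v\|_{H^1(B_1(y))}\le Ce^{-\nu y_1}E[z](y,s)\le C .
\]
By $(f)$, we have $|h(v)|\le C(|v|^q+|v|^p)$. Since $H^1(B_1)$ is embedded in $L^{2p}(B_1)$, it follows that
$\|N\|_y\le Ce^{\nu y_1}\|v\|_{H^1(B_1(y))}^q$. This implies all three bounds.
\end{proof}

\subsection{Proof of the weighted energy inequality}

\begin{proof}[Proof of Lemma \ref{energy}]
After a translation we may assume $y^0=0$, so that $b=0$. On radial functions, the operator
$\Delta_d=\Delta+(d-n)y_1^{-1}\pd_1$ is the radial Laplacian in dimension $d$. With $X=|y|^2/(4k\tau)$, a
computation gives
\begin{equation}\label{super}
\tau\,\frac{(\pd_\tau-\Delta_d)\f_d}{\f_d}
=\ep+\frac{X\big((k-d/2)X-(1+d/2)\big)}{(1+X)^2}
\ge\ep-\frac{(1+d/2)^2}{4(k-d/2)}\ge\frac\ep2
\end{equation}
for $k\ge k_0$, if $k_0$ is large. We also have
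\begin{equation}\label{der}
\frac{|\pd_\tau\f_d|+|\nabla^2\f_d|}{\f_d}+\frac{|\nabla\f_d|^2}{\f_d^2}\le\frac C\tau,\qquad
\frac{|\pd_1\f_d|}{\f_d}\le\frac{|y_1|}{2\tau}.
\end{equation}

Write $\rho=\rho[w]$ and $D=D[w]$. Multiplying \eqref{weq} by $2w_s+w$, we obtain
\[
\pd_s\rho-\dv\big((2w_s+w)\nabla w\big)+D=0 .
\]
For solutions in our class this identity is justified by mollification, since $\cN(\cdot,w)$ is locally square
integrable. The growth assumptions allow us to integrate it against $\Phi$:
\[
\Sigma'+\int D\Phi=\frac12\int w^2(\Phi_s+\Delta\Phi)
+\int\Big(\big(\rho-\tfrac12w^2\big)\Phi_s-2w_s\nabla w\cdot\nabla\Phi\Big).
\]
We use \eqref{der} and $\tau^{-1}|ww_s|\le\tau^{-1/2}w_s^2+\tau^{-3/2}w^2$. They show that the last integral is at
most $C\int(\tau^{-1/2}D+\tau^{-3/2}w^2)\Phi$.

Write $\Phi=\f^-/\f^+$, where $(\f^-,\f^+)=(1,\f_d)$ in the cases (i), (ii) and $(\f^-,\f^+)=(\f_{n+2},1)$ in the
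case (iii). In the case (i), put $\Theta=1$. In the other cases, put
\[
\Theta=y_1\quad(y_1\ge1),\qquad \Theta=e^{y_1-1}\quad(y_1\le1).
\]
The vector field $Y=\nabla\log(\Theta\f^+)$ is bounded and Lipschitz. Expanding
$\int|\nabla w-wY|^2\Phi\ge0$, we obtain the Hardy-type inequality
\[
\int D\Phi\ge\int|\nabla w|^2\Phi\ge-\int w^2V,\qquad V=\dv(\Phi Y)+|Y|^2\Phi .
\]
We apply it to the fraction $1-2\delta$ of $\int D\Phi$ and find
\begin{equation}\label{last}
\Sigma'+(2\delta-C\tau^{-1/2})\int D\Phi
\le\int w^2\Big(\tfrac12(\Phi_s+\Delta\Phi)+V-2\delta V+C\tau^{-3/2}\Phi\Big).
\end{equation}

We have
\[
\frac V\Phi=\frac{\Delta(\Theta\f^+)}{\Theta\f^+}+\nabla\log\Phi\cdot Y .
\]
Since $\Theta\f^-=\Phi\,\Theta\f^+$, the Leibniz rule gives
\[
\frac12(\Phi_s+\Delta\Phi)+V
=\frac\Phi2\left(\frac{(\pd_s+\Delta)(\Theta\f^-)}{\Theta\f^-}-\frac{(\pd_s-\Delta)(\Theta\f^+)}{\Theta\f^+}\right).
\]
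In the region $y_1>1$, and everywhere in the case (i), we have $\Delta\Theta=0$ and
$\Delta(\Theta\f_d)=\Theta\Delta_d\f_d$. By \eqref{super}, the last expression is at most $-\ep\Phi/(4\tau)$ there.
By \eqref{der}, we have $|V|\le C\Phi/\tau$ in the same region. The coefficient of $w^2$ in \eqref{last} is thus at most
\[
\Big(-\frac\ep4+C\delta+C\tau^{-1/2}\Big)\frac\Phi\tau
\]
there. We first choose $\delta$ small and then $\tau_0$ large, so that this quantity is negative and
$2\delta-C\tau^{-1/2}\ge\delta$ for $\tau\ge\tau_0$. In the remaining region $y_1<1$, we have
$\Theta'=\Theta''=\Theta$, so the coefficient of $w^2$ is at most $C\Phi$. This proves \eqref{en1}.
\end{proof}

\begin{thebibliography}{HNRR}
\small

\bibitem[AW]{AW} D. G. Aronson and H. F. Weinberger, Multidimensional nonlinear diffusion arising in population
genetics, Adv. Math. {\bf 30} (1978), 33--76.

\bibitem[A]{A} M. Avery, Front selection in reaction-diffusion systems via diffusive normal forms,
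Arch. Ration. Mech. Anal. {\bf 248} (2024).

\bibitem[AHS]{AHS} M. Avery, M. Holzer and A. Scheel, Selection mechanisms in front invasion, arXiv:2512.07764.

\bibitem[AS]{AS} M. Avery and A. Scheel, Universal selection of pulled fronts,
Commun. Amer. Math. Soc. {\bf 2} (2022), 172--231.

\bibitem[BBD]{BBD} J. Berestycki, \'E. Brunet and B. Derrida, A new approach to computing the asymptotics of the
position of Fisher-KPP fronts, EPL {\bf 122} (2018), 10001.

\bibitem[BCN]{BCN} E. Bouin, V. Calvez and G. Nadin, Hyperbolic traveling waves driven by growth,
Math. Models Methods Appl. Sci. {\bf 24} (2014), 1165--1195.

\bibitem[B]{B} M. Bramson, Convergence of solutions of the Kolmogorov equation to travelling waves,
Mem. Amer. Math. Soc. {\bf 44} (1983), no. 285.

\bibitem[D]{D} A. Ducrot, On the large time behaviour of the multi-dimensional Fisher--KPP equation with compactly
supported initial data, Nonlinearity {\bf 28} (2015), 1043--1076.

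\bibitem[DO]{DO} S. R. Dunbar and H. G. Othmer, On a nonlinear hyperbolic equation describing transmission lines,
cell movement, and branching random walks, in: Nonlinear Oscillations in Biology and Chemistry, Springer, 1986.

\bibitem[ES]{ES} U. Ebert and W. van Saarloos, Front propagation into unstable states: universal algebraic
convergence towards uniformly translating pulled fronts, Physica D {\bf 146} (2000), 1--99.

\bibitem[GJ]{GJ} Th. Gallay and R. Joly, Global stability of travelling fronts for a damped wave equation with
bistable nonlinearity, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 42} (2009), 103--140.

\bibitem[GR1]{GR1} Th. Gallay and G. Raugel, Stability of travelling waves for a damped hyperbolic equation,
Z. Angew. Math. Phys. {\bf 48} (1997), 451--479.

\bibitem[GR2]{GR2} Th. Gallay and G. Raugel, Scaling variables and stability of hyperbolic fronts,
SIAM J. Math. Anal. {\bf 32} (2000), 1--29.

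\bibitem[G]{G} J. G\"artner, Location of wave fronts for the multi-dimensional K-P-P equation and Brownian first
exit densities, Math. Nachr. {\bf 105} (1982), 317--351.

\bibitem[H]{H} K. P. Hadeler, Hyperbolic travelling fronts, Proc. Edinburgh Math. Soc. {\bf 31} (1988), 89--97.

\bibitem[HNRR]{HNRR} F. Hamel, J. Nolen, J.-M. Roquejoffre and L. Ryzhik, A short proof of the logarithmic Bramson
correction in Fisher-KPP equations, Netw. Heterog. Media {\bf 8} (2013), 275--289.

\bibitem[HO]{HO} T. Hosono and T. Ogawa, Large time behavior and $L^p$-$L^q$ estimate of solutions of 2-dimensional
nonlinear damped wave equations, J. Differential Equations {\bf 203} (2004), 82--118.

\bibitem[KPP]{KPP} A. N. Kolmogorov, I. G. Petrovskii and N. S. Piskunov, \'Etude de l'\'equation de la diffusion avec
croissance de la quantit\'e de mati\`ere et son application \`a un probl\`eme biologique,
Bull. Univ. \'Etat Moscou A {\bf 1} (1937), 1--25.

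\bibitem[MN]{MN} P. Marcati and K. Nishihara, The $L^p$-$L^q$ estimates of solutions to one-dimensional damped wave
equations and their application to the compressible flow through porous media,
J. Differential Equations {\bf 191} (2003), 445--469.

\bibitem[MMP]{MMP} P. Michel, S. Mischler and B. Perthame, General relative entropy inequality: an illustration on
growth models, J. Math. Pures Appl. {\bf 84} (2005), 1235--1260.

\bibitem[MRR]{MRR} L. Mytnik, J.-M. Roquejoffre and L. Ryzhik, Fisher-KPP equation with small data and the extremal
process of branching Brownian motion, Adv. Math. {\bf 396} (2022).

\bibitem[N]{N} K. Nishihara, $L^p$-$L^q$ estimates of solutions to the damped wave equation in 3-dimensional space and
their application, Math. Z. {\bf 244} (2003), 631--649.

\bibitem[NRR]{NRR} J. Nolen, J.-M. Roquejoffre and L. Ryzhik, Convergence to a single wave in the Fisher-KPP equation,
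Chin. Ann. Math. Ser. B {\bf 38} (2017), 629--646.

\bibitem[RRR]{RRR} J.-M. Roquejoffre, L. Rossi and V. Roussier-Michon, Sharp large time behaviour in $N$-dimensional
Fisher-KPP equations, Discrete Contin. Dyn. Syst. {\bf 39} (2019), 7265--7290.

\bibitem[SW]{SW} S. Sakata and Y. Wakasugi, Movement of time-delayed hot spots in Euclidean space,
Math. Z. {\bf 285} (2017), 1007--1040. Statements are numbered as in the arXiv version of February 2016.

\bibitem[SoW]{SoW} M. Sobajima and Y. Wakasugi, Weighted energy estimates for wave equation with space-dependent
damping term for slowly decaying initial data, Commun. Contemp. Math. {\bf 21} (2019).

\bibitem[Str]{Str} W. A. Strauss, Nonlinear Wave Equations, CBMS Regional Conference Series in Mathematics 73,
Amer. Math. Soc., 1989.

\bibitem[St]{St} M. Struwe, On the evolution of harmonic maps in higher dimensions,
J. Differential Geom. {\bf 28} (1988), 485--502.

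\bibitem[TY]{TY} G. Todorova and B. Yordanov, Critical exponent for a nonlinear wave equation with damping,
J. Differential Equations {\bf 174} (2001), 464--489.

\end{thebibliography}

\end{document}
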